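# The Noetherian rings over which the Poincaré–Birkhoff–Witt theorem holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all commutative Noetherian rings $K$ such that every Lie $K$-algebra embeds in an associative $K$-algebra. They are exactly the rings over which the full Poincaré–Birkhoff–Witt theorem holds, and they are recognized by an explicit condition on the quotients $K/\mathfrak m^3$. As a first step we prove Cohn's conjecture for every prime.

## 1. Introduction

Rings of scalars are commutative with $1$. A Lie $K$-algebra $L$ is *special* if $L\to U(L)$ is injective. It *satisfies PBW* if $S(L)\to\operatorname{gr}U(L)$ is bijective.

**Previous results.** PBW holds if $L$ is a free module (Birkhoff, Witt), if $K$ is a principal ideal domain (Lazard [La]) or a Dedekind domain (Cartier [Ca]), and if $K\supseteq\mathbb Q$ (Cohn [Co]). Higgins [Hi] introduced module invariants whose vanishing implies PBW. They vanish for direct limits of direct sums of cyclic modules.

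Shirshov [Sh] and Cartier found non-special algebras in characteristic $2$. Cohn proposed an example in each characteristic $p$. Bokut, Chen and Chen [BCC] record its non-speciality as a conjecture and prove it for $p=2,3,5$. All these counterexamples have embedding dimension three.

To my knowledge, no criterion on $K$ was known, and the question was undecided even for $\mathbb Z[t]$ and for non-maximal quadratic orders. We settle it for all Noetherian rings.

**Theorem 1.** *For a Noetherian ring $K$ the following are equivalent.*

1. *Every Lie $K$-algebra satisfies PBW.*
2. *Every Lie $K$-algebra is special.*
3. *Every maximal ideal $\mathfrak m$ whose residue field $k$ has positive characteristic satisfies one of the following, where $h_i=\dim_k\mathfrak m^i/\mathfrak m^{i+1}$:*
   - *(a) $h_1\le1$;*
   - *(b) $h_1=2$ and $h_2\le1$;*
   - *(c) $h_1=h_2=2$, and the binary quadratic form spanning the kernel of $S^2(\mathfrak m/\mathfrak m^2)\to\mathfrak m^2/\mathfrak m^3$ has nonzero discriminant.*

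For example:

- PBW holds over $k[x,y]/(xy)$, $\mathbb Z[t]/(pt)$ and the group ring $\mathbb Z[C_p]$.
- Non-special algebras exist over $\mathbb Z[t]$, $\mathbb Z[t]/(t^2)$, $\mathbb F_p[x,y]$ and $\mathbb F_p[t^2,t^3]$.
- PBW holds over the order of conductor $f$ in a quadratic field of discriminant $d$ exactly when $f$ is squarefree and prime to $d$. Indeed, above $p\mid f$ the form in (c) has discriminant $(f/p)^2d \bmod p$. So PBW holds over $\mathbb Z[3i]$ and fails over $\mathbb Z[2i]$.

**Theorem 2 (Cohn's conjecture).** *Let $k$ be a field of characteristic $p>0$ and $K=k[y_1,y_2,y_3]/(y_1^p,y_2^p,y_3^p)$. Then*
$$\mathcal L_p=\operatorname{Lie}_K(x_1,x_2,x_3\mid y_3x_3=y_1x_1+y_2x_2)$$
*is not special.*

In Theorem 1, (1)⇒(2) is immediate. We prove (2)⇒(3) in §3, for arbitrary commutative rings, by transporting counterexamples along blow-ups. The test rings there were suggested by the tame–wild dichotomy of Klingler and Levy [KL].

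We prove (3)⇒(1) in §§4–6. The main external input is the classification of modules over a node [NR, Le], stated in §6. The main new ingredient is the combinatorial lemma of §5.

## 2. Proof of Theorem 2

Grade $F=K\otimes_k\operatorname{Lie}_k(x_1,x_2,x_3)$ by bracket length, and also by $\mathbb Z^3$, with $\deg x_i=e_i$ and $\deg y_i=-e_i$. The relator $r=y_3x_3-y_1x_1-y_2x_2$ has degree $0$ and length $1$.

Let $E$ be the length-$p$ component of $\operatorname{Lie}_k(u_1,u_2,u_3)$. The substitution $u_i\mapsto y_ix_i$ identifies $E$ with the component of $F$ of degree $0$ and length $p$. Indeed, a monomial $y^\alpha$ with $|\alpha|=p$ vanishes only if $\alpha=pe_i$, and the free Lie algebra is zero in that multidegree.

The ideal generated by $r$ is spanned over $k$ by the elements $y^\beta\operatorname{ad}x_{i_1}\cdots\operatorname{ad}x_{i_m}(r)$. Such an element has degree $0$ exactly when $y^\beta=y_{i_1}\cdots y_{i_m}$. Hence the component of $\mathcal L_p$ of degree $0$ and length $p$ is the length-$p$ component of
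$$\operatorname{Lie}_k(u_1,u_2,u_3\mid u_3=u_1+u_2)=\operatorname{Lie}_k(u_1,u_2).$$

By Jacobson's formula, $(u_1+u_2)^p-u_1^p-u_2^p$ is a nonzero Lie polynomial of length $p$. It therefore gives a nonzero element of $\mathcal L_p$. Its image in $U(\mathcal L_p)$ is $(y_3x_3)^p-(y_1x_1)^p-(y_2x_2)^p=0$. ∎

## 3. Necessity

Call a ring *bad* if it has a non-special Lie algebra.

**Lemma 3 (blowing up).** *Let $I$ be an ideal of $K$, let $K'$ be a commutative $K$-algebra, and let $\phi:I\to K'$ be $K$-linear. Suppose $\phi(I)$ contains $1$ and generates $K'$ as a $K$-algebra. If $K'$ is bad, then so is $K$.*

*Proof.* Choose $c\in I$ with $\phi(c)=1$. Let $L'$ be a non-special Lie $K'$-algebra, and let $\pi:F\to L'$ be a surjection from a free Lie $K$-algebra. Since $F$ is a free module, $IF=I\otimes F$. Thus there is a $K$-linear map
$$\psi:IF\to L',\qquad af\mapsto\phi(a)\pi(f).$$
We have $\psi[v,f]=[\psi v,\pi f]$, so $R=\ker\psi$ is an ideal of $F$. Put $L=F/R$.

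For $z_1,\dots,z_n\in L'$ with $n\ge1$, choose lifts $f_i\in F$ and set
$$\theta(z_1,\dots,z_n)=cf_1\cdots f_n\in U(L).$$
This is independent of the lifts because $c\ker\pi\subseteq R$, and it is $K$-multilinear.

If $a\in I$ and $g$ lifts $\phi(a)z_i$, then $cg-af_i\in R$. Therefore
$$\theta(z_1,\dots,\phi(a)z_i,\dots,z_n)=af_1\cdots f_n,$$
independently of $i$. So $\theta$ is $K'$-balanced, and it defines an additive map on the positive part of the tensor algebra $T_{K'}(L')$. This map kills the defining ideal of $U(L')$.

Let $z=\pi(f)\ne0$ vanish in $U(L')$. Then $cf=\theta(z)$ vanishes in $U(L)$. But $cf\neq0$ in $L$, since $\psi(cf)=z$. ∎

We use two special cases.

- **(B1)** A ring with a bad quotient is bad. (Take $I=K$.)
- **(B2)** Let $A$ be a quotient ring of $K$, and suppose an ideal of $K$ maps $K$-linearly onto $A^{r+1}$. If $A[s_1,\dots,s_r]$ is bad, then so is $K$. (Identify $A^{r+1}$ with the polynomials of degree at most $1$.)

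**Lemma 4.** *Let $k$ be a field of positive characteristic.*

1. *If $K/\mathfrak m=k$ and some ideal $I$ has $\dim_kI/\mathfrak mI\ge3$, then $K$ is bad.*
2. *The ring $k[s,t]/(t^2)$ is bad.*

*Proof.* By Theorem 2 and (B1), $k[s_1,s_2,s_3]$ is bad. The ideal $(s,t)^3$ of $k[s,t]$ maps onto $k^4$, so $k[s,t]$ is bad by (B2). Applying (B2) again gives (1).

In particular $k[s,u]/(s^3)$ is bad, using the ideal $(s,u)^2$. In $k[s,t]/(t^2)$, the ideal $I=(t,s^3)$ satisfies $I/I^2\cong(k[s]/(s^3))^2$. So (B2) gives (2). ∎

Now suppose condition (3) of Theorem 1 fails at $\mathfrak m$. If $h_1\ge3$, Lemma 4 shows that $K$ is bad.

Otherwise $h_1=2$, and the space of quadratic relations is contained in the span of a nonzero form of discriminant zero. After scaling and changing variables, this form is $X^2$, or it is $X^2-\bar aY^2$ with $\operatorname{char}k=2$ and $\bar a$ a nonsquare. By (B1) we may therefore assume that $K$ is local and
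$$\mathfrak m=(x,y),\qquad \mathfrak m^3=0,\qquad x^2=ay^2,\qquad xy,\ y^2\text{ form a basis of }\mathfrak m^2.$$
Here either $a=0$, or $\operatorname{char}k=2$ and $\bar a\notin k^2$.

Suppose a $K/\mathfrak m^2$-algebra $K'$ contains an element $s$ with $ys=x$ and $xs=ay$. Then there is a $K$-linear map
$$\phi:\mathfrak m\to K',\qquad \phi(y)=1,\quad\phi(x)=s.\tag{1}$$
Indeed, if $\alpha x+\beta y=0$, then $\alpha=\alpha_1x+\alpha_2y$ and $\beta=\beta_1x+\beta_2y$, where $\alpha_1a+\beta_2$ and $\alpha_2+\beta_1$ lie in $\mathfrak m$. Hence $\alpha s+\beta=(\alpha_1a+\beta_2)y+(\alpha_2+\beta_1)x=0$ in $K'$.

### The case $a=0$

Take
$$K'=(K/\mathfrak m^2)[s]/(s^4,\ x-ys,\ xs).$$
Then $K'/\mathfrak mK'=k[s]/(s^4)$. The $k[s]/(s^4)$-module $\mathfrak mK'$ has generators $x,y$ and relations $x=ys$, $xs=0$, so it has length $2$. Thus $K'$ has length $6$.

The ideal $I=(y,s^2)$ has square zero, and $K'/I=A:=k[s]/(s^2)$. So $I$ is a two-generated $A$-module of length $4$, which forces $I\cong A^2$. By Lemma 4(2) and (B2), $K'$ is bad. By (1) and Lemma 3, $K$ is bad.

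### The inseparable case

Suppose that $K$ is not bad. We first show, using the mechanism behind the examples of Shirshov and Cartier, that every alternating matrix $\Omega$ over $K$ satisfies
$$\Omega=\Omega Z+Z^{T}\Omega\quad\text{for some matrix }Z\text{ over }K.\tag{2}$$

Let $M=\operatorname{coker}\Omega$, with generators $e_i$. Consider the two-step nilpotent Lie algebra $M\oplus\Lambda^2M$ with $[v,w]=v\wedge w$. In its enveloping algebra,
$$\sum_{i<j}\Omega_{ij}[e_i,e_j]=\sum_j\Big(\sum_i\Omega_{ij}e_i\Big)e_j=0.$$
By speciality, $\sum_{i<j}\Omega_{ij}e_i\wedge e_j$ vanishes in $\Lambda^2M$. In the exterior square of the free module it is therefore a sum of terms $\Omega v\wedge w$. This gives (2) with $Z=\sum vw^T$.

Now put
$$\Gamma=(K/\mathfrak m^2)[u]/(u^2-a,\ x-yu).$$
This local ring has residue field $k'=k(\sqrt{\bar a})$ and maximal ideal $y\Gamma\cong k'$. The map (1) from $\mathfrak m$ to $\Gamma$ is surjective. Applying it to (2), we see that every alternating form $\omega$ on $\Gamma^m$ satisfies
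$$\omega(Zv,w)+\omega(v,Zw)=\omega(v,w)\tag{3}$$
for some matrix $Z$ **with entries in $K$**. We construct a form for which this is impossible.

Let $W=k^{18}$ have basis $e_{d,i},e'_{d,i}$ ($0\le i\le d$) and $f_{d,i},f'_{d,i}$ ($1\le i\le d$), where $d=0,1,2$. Define alternating forms by
$$\omega_0(e_{d,i},f_{d,i})=1,\qquad\omega_1(e_{d,i-1},f_{d,i})=1,$$
with the same formulas for primed vectors and all other pairings zero. Over $k[s]$, and after any specialization of $s$, the radical of $\omega_0+s\omega_1$ has basis
$$v_d(s)=\sum_is^ie_{d,i},\qquad v'_d(s)=\sum_is^ie'_{d,i}\qquad(d=0,1,2).$$
So the radical $E\subset W\otimes k'$ of $\omega_0+u\omega_1$ has basis
$$g_d=v_d(u)+u\,v'_d(u),\qquad g'_d=v'_d(u).$$
Let $\eta$ be the symplectic form on $E$ with mutually orthogonal hyperbolic pairs $(g_0,g'_2)$, $(g'_0,g'_1)$, $(g_1,g_2)$.

Lift $\omega_0+u\omega_1$ to an alternating form $\omega$ over $\Gamma$. On lifts of vectors of $E$, its values lie in $y\Gamma$ and do not depend on the lifts. Adding $y$ times an alternating form, we arrange that these values are given by $y\eta$.

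Suppose $Z$ satisfies (3). Its reduction $\bar Z\in\operatorname{End}_kW$ satisfies (3) for each of $\omega_0$ and $\omega_1$. So it preserves the radicals above, and its restriction to $E$ satisfies (3) for $\eta$. Summing over the three hyperbolic pairs gives
$$\operatorname{tr}(\bar Z|_E)=3=1.$$

On the other hand, $\bar Z$ does not raise degrees in $W[s]$. It therefore preserves $E_d=\langle g_j,g'_j:j\le d\rangle$, and it acts on $E_d/E_{d-1}$ by a matrix with entries in $k$ in the basis $v_d(u),v'_d(u)$. By (3) it also preserves
$$E_1^\perp=\langle g_0,g_1\rangle,\qquad E_0^\perp=\langle g_0,g'_0,g_1,g_2\rangle.$$
Hence $g_d$ is an eigenvector in $E_d/E_{d-1}$ for each $d$.

A matrix $\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}$ over $k$ with eigenvector $(1,u)^T$ satisfies $\gamma+\delta u=\beta\bar a+\alpha u$. So $\alpha=\delta$ and its trace is $0$. Thus $\operatorname{tr}(\bar Z|_E)=0$, a contradiction.

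This proves (2)⇒(3) in Theorem 1. ∎

## 4. Sufficiency: reduction to a node

We use a version of Higgins's invariant, expressed in group homology. Let $M$ be a $K$-module and $n\ge2$. A transposition $\tau\in S_n$ and a $\tau$-fixed element $z\in M^{\otimes n}$ define a class $[\tau,z]\in H_1(S_n,M^{\otimes n})$, additive in $z$. Call this class *diagonal* if $\tau=(ij)$ and $z=\lambda\, m_1\otimes\dots\otimes m_n$ with $\lambda\in K$ and $m_i=m_j$. Put
$$B_n(M)=H_1(S_n,M^{\otimes n})/\langle\text{diagonal classes}\rangle.$$
Call $M$ *straight* if all $B_n(M)$ vanish.

The functor $B_n$ commutes with direct limits. If $JM=0$, it is the same whether computed over $K$ or over $K/J$.

**Lemma 5.** *Direct sums of cyclic modules are straight. If $M$ is straight and $F$ is free, then $M\oplus F$ is straight.*

*Proof.* In the first case the tensor power is a direct sum of modules induced from trivial modules $K/J$ of Young subgroups $Y$. Apply Shapiro's lemma: $H_1(Y,K/J)=Y^{\rm ab}\otimes K/J$ is spanned by diagonal classes.

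In the second case the summands are induced from $M^{\otimes j}$, viewed as a module for $S_j\times Y$, where $Y$ permutes equal basis vectors of $F$. The group $H_1(S_j\times Y,M^{\otimes j})$ is generated by the images of $H_1(S_j,M^{\otimes j})$ and $Y^{\rm ab}\otimes M^{\otimes j}$. Both are spanned by diagonal classes. ∎

Write $M=F/R$ with $F$ free. Let $N_n=\ker(F^{\otimes n}\to M^{\otimes n})$, and let $\Delta$ be the augmentation ideal of $K[S_n]$. By Lemma 5, the image of $H_1(S_n,F^{\otimes n})$ in $H_1(S_n,M^{\otimes n})$ is the span of the diagonal classes. The long exact sequence gives
$$B_n(M)\cong (N_n\cap\Delta F^{\otimes n})/\Delta N_n.\tag{4}$$
In particular, $B_n$ commutes with flat base change.

**Lemma 6 (cf. [Hi]).** *A Lie algebra whose underlying module is straight satisfies PBW.*

*Proof.* Write $L=F/R$ with $F$ a free Lie algebra. Then $F$ is a free module, so $\operatorname{gr}U(F)=S(F)$. Let $\rho:T(F)\to U(F)$ be the natural map. The kernel of $U(F)\to U(L)$ is $\mathcal I=\sum_n\rho(N_n)$, where $N_1=R$.

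Interchanging adjacent factors changes a product by a term containing their bracket. As $R$ is an ideal, this gives $\rho(\Delta N_n)\subseteq\rho(N_{n-1})$.

Write a nonzero $u\in\mathcal I$ as $\sum_{j\le n}\rho(t_j)$, with $t_j\in N_j$ and $n$ minimal. If $t_n$ vanished in $S^nF$, then (4) would give $t_n\in\Delta N_n$, contradicting minimality. So the symbol of $u$ is the image of $t_n$, which lies in $R\,S(F)$. Hence $\operatorname{gr}\mathcal I=R\,S(F)$ and $\operatorname{gr}U(L)=S(L)$. ∎

We prove the following in §6.

**Proposition 7.** *Let $D_1,D_2$ be discrete valuation rings with a common residue field $k$. Every module of finite length over $D_1\times_kD_2$ is straight.*

*Proof of (3)⇒(1), assuming Proposition 7.* By Lemma 6 it suffices to show that every $K$-module $M$ is straight. We may assume that $M$ is finitely generated and $K$ is local. If the residue characteristic is $0$, then $K\supseteq\mathbb Q$ and $H_1(S_n,-)=0$. So assume it is positive.

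If every $M/\mathfrak m^jM$ is straight, then (4), with $F$ of finite rank, gives
$$N_n\cap\Delta F^{\otimes n}\subseteq\Delta N_n+\mathfrak m^jF^{\otimes n}\quad\text{for all }j.$$
By Krull's intersection theorem, $M$ is then straight. So we may assume $K$ is Artinian. In case (a), $M$ is a direct sum of cyclic modules and Lemma 5 applies.

For the remaining cases we use the following observation. If $K$ has simple socle, then $K$ is self-injective. Any element of $M$ not killed by the socle then generates a free direct summand. By Lemma 5, it suffices in this situation to treat $K/\operatorname{soc}K$.

Let $h_1=2$ and let $Q$ be the space of quadratic relations. In odd characteristic the discriminant is a nondegenerate ternary quadratic form, so it cannot vanish on a plane. Thus (b) or (c) implies that either $Q$ contains a form of nonzero discriminant, or $\operatorname{char}k=2$ and $Q=\langle X^2,Y^2\rangle$.

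In the latter case $\mathfrak m^3=0$, and the socle is the simple module $(xy)=\mathfrak m^2$. Passing to $K/\mathfrak m^2$ reduces us to the former case.

So let $Q$ contain a form of nonzero discriminant. If it is irreducible, adjoin to $K$ a root of a monic lift of the corresponding quadratic polynomial. This extension is faithfully flat and local, and $\mathfrak m$ generates its maximal ideal. We may therefore assume that $\mathfrak m=(x,y)$ with $xy\in\mathfrak m^3$.

If $xy\in\mathfrak m^j$ with $j\ge3$, write $xy=x\beta+y\alpha$ with $\alpha,\beta\in\mathfrak m^{j-1}$. Then $(x-\alpha)(y-\beta)=\alpha\beta\in\mathfrak m^{j+1}$. Iterating, we may assume $xy=0$.

Now $(x)$ and $(y)$ are uniserial modules. If $(x)\cap(y)\ne0$, this intersection is the simple socle of each of them, and hence of $K$. So we may factor it out. We are left with $K=K/(y)\times_kK/(x)$. Both factors are Artinian local principal ideal rings, hence quotients of discrete valuation rings [Hu]. Proposition 7 applies. ∎

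## 5. A mountain-climbing lemma

Tensor powers of modules over a node are governed by a variant of the classical mountain-climbing problem. The tolls below do not occur in the application, but the induction creates them.

Fix $n\ge2$. A *system* consists of the following data.

- A finite set of real *levels*, each designated as exactly one of a valley level, a peak level or a toll level.
- $n$ *tracks*. Each is the graph of a continuous periodic function $\mathbb R\to\mathbb R$, made of finitely many strictly monotone *slopes* per period. Its local minima (*valleys*) lie at valley levels, and its local maxima (*peaks*) lie at peak levels.
- A real *weight* for each point of a track at a toll level, assigned periodically.

Slopes are called ascending or descending as read from left to right. A *position* places one climber on each track, all at the same height, which is not a level. Exactly one climber, the *leader*, must be on an ascending slope.

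The party moves up or down, keeping a common height, subject to these rules.

- **At a toll level**, add the $n$ weights. The party passes if the sum is zero. It is *blocked* and turns back if the sum is negative. It *crashes* if the sum is positive.
- **At a valley level**, the party passes if nobody is at a valley. It crashes if somebody is at a valley but the leader is not. If the leader is at a valley, the party is at a *junction*. It must go back up, and any climber at a valley may be chosen as leader. That climber takes the ascending slope of its valley, and all the others take descending slopes.
- **At a peak level**, the same rules apply with peaks in place of valleys, and the party goes back down from a junction.

Moves are reversible, so positions fall into equivalence classes. A class is *safe* if no crash can be reached from it. The rules are invariant under a half-turn of the plane. Let $t_i$ be the horizontal coordinate of climber $i$.

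**Lemma 8.** *Suppose tracks $1$ and $2$ are identical, including their weights. If $t_1-t_2$ is bounded on a safe class $P$, then so is $t_1$.*

*Proof.* Take a counterexample with the least total number of extrema per period. The modifications below preserve periods and treat identical tracks identically.

Choose a slope whose height range $[\nu,\mu]$ is minimal under inclusion. Call a slope *full* if its range contains $[\nu,\mu]$. Minimality gives:

$(*)$ A slope with an end at height $\nu$ or $\mu$ is full. A slope with one end in $(\nu,\mu)$ has its other end outside $[\nu,\mu]$.

For a full slope $\sigma$, let $w(\sigma)$ be the vector of its weights at the toll levels in $(\nu,\mu)$. When all climbers are on full slopes, the sum of their vectors is the *toll vector*. The *charge* of an extremum at height $\nu$ or $\mu$ is
$$w(\text{its ascending slope})-w(\text{its descending slope}).$$

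**Step 1. We may assume that all valleys at height $\nu$ have the same charge, and likewise all peaks at height $\mu$.**

Consider a junction of $P$ at height $\nu$. It has one upward branch for each climber $j$ at a valley. Let $\alpha_j$ be the charge of that valley.

Since $P$ is unbounded, some branch $i$ leads to another junction. By $(*)$, that junction has height at least $\mu$. So all the slopes involved in the original junction are full, and branch $i$ has toll vector zero. Branch $j$ then has toll vector $\alpha_j-\alpha_i$.

Order vectors lexicographically, reading the tolls upwards. Safety gives $\alpha_j\le\alpha_i$. If $\alpha_j<\alpha_i$, branch $j$ is blocked before it reaches any other junction.

Replace $\nu$ by several valley levels very close to $\nu$, one for each charge, placing valleys of larger charge higher. At each junction above, exactly the branches of maximal charge remain, and no crash is created. Passages through $\nu$ with nobody at a valley are unaffected. Do the same simultaneously at $\mu$, reading tolls downwards and placing peaks of larger charge lower.

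The only effect on $P$ is to remove some blocked branches, so we still have a minimal counterexample. Among the slopes that had range $[\nu,\mu]$, choose one whose new range is minimal. For a small enough perturbation it is minimal among all slopes. Rename its range $[\nu,\mu]$. This proves Step 1.

**Step 2. Motion in a strip.**

Consider a horizontal strip slightly wider than $[\nu,\mu]$ and containing no additional levels. By $(*)$, each connected *piece* of a track in the strip is one of the following:

- a *cap*, with a single peak in $(\nu,\mu)$ and both ends at the bottom;
- a *cup*, with a single valley in $(\nu,\mu)$ and both ends at the top;
- a *zigzag*, consisting of one or more full slopes joined at heights $\nu$ and $\mu$.

Suppose all climbers are on zigzags and the toll vector is zero. By Step 1, the toll vector remains zero after each junction in the strip.

Number the slopes of the $j$-th zigzag from left to right by an interval $[l_j,r_j]$ of $\frac12\mathbb Z$, possibly infinite, so that descending slopes get integers. A *state* is a tuple $s\in\prod_j[l_j,r_j]$ with exactly one non-integral coordinate $s_i$, that of the leader. The rules become:

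- **(Z1)** The leader may transfer $\frac12$ to or from any other coordinate, provided both remain in their intervals.
- **(Z2)** If $s_i=l_i$, going down leaves the strip if $s_j=r_j$ for all $j\ne i$, and crashes otherwise.
- **(Z3)** If $s_i=r_i$, going up leaves the strip if $s_j=l_j$ for all $j\neq i$, and crashes otherwise.

We claim:

$(\dagger)$ If $s$ belongs to $P$, every state $s'$ with the same coordinate sum can be reached from $s$ by moves (Z1).

It suffices to decrease $\sum_j|s_j-s'_j|$ when $s\ne s'$. Let $i$ be the leader of $s$. If $s_i\ne s'_i$, one transfer does this.

Otherwise there are $j,j'$ with $s_j\le s'_j-1$ and $s_{j'}\ge s'_{j'}+1$. If $s_i>l_i$, the successive transfers $i\to j$, $j'\to j$, $j'\to i$ move one unit from $j'$ to $j$. If $s_i<r_i$, perform these transfers in the reverse order. Finally, if $l_i=r_i$, safety forces $l_j=r_j$ for all $j$, so there is only one state. This proves $(\dagger)$.

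**Step 3. All zigzags are finite.**

By periodicity, an infinite zigzag is an entire track. If one exists, the party never leaves the strip, and each climber stays on one piece. As $t_1$ is unbounded, tracks $1$ and $2$ are infinite zigzags.

Climber $1$ crosses entire slopes, so the party crosses the whole interval $(\nu,\mu)$. Hence all climbers are on zigzags and the toll vector is zero. Now $(\dagger)$ makes $t_1-t_2$ unbounded, a contradiction.

**Step 4. Straightening the zigzags.**

A finite zigzag has *length* $\ell=r-l$ and one of four types.

| Type | Left end | Right end | Length |
|---|---|---|---|
| ascent | bottom | top | in $\mathbb Z$ |
| descent | top | bottom | in $\mathbb Z$ |
| arch | bottom | bottom | in $\frac12+\mathbb Z$ |
| bowl | top | top | in $\frac12+\mathbb Z$ |

Replace the levels in the strip by five layers, listed from bottom to top:

1. a copy of the toll and peak levels in $(\nu,\mu)$;
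2. one peak level for each arch length, with longer arches higher;
3. one new toll level;
4. one valley level for each bowl length, with longer bowls lower;
5. a copy of the toll and valley levels in $(\nu,\mu)$.

Redraw each piece with the same endpoints. Put caps in layer 1 and cups in layer 5, keeping their weights. Turn each arch into a single peak in layer 2, and each bowl into a single valley in layer 4. Make ascents and descents monotone, with weights $-\ell$ and $+\ell$ respectively in layer 3. In layer 1, each strand of a redrawn zigzag carries the weights of the old slope at its bottom endpoint. In layer 5 it carries those of the old slope at its top endpoint.

We claim that every entry of $P$ into the strip leads to the same exits in the new system as in the old one, and to no crash inside the strip. By symmetry, consider an entry from below, with leader $i$.

If somebody is on a cap, the party cannot rise above the lowest occupied cap. The motion is then reproduced exactly in layer 1. If everybody is on a zigzag and the toll vector is nonzero, the party is blocked at the same toll in both systems.

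In the remaining case, Step 2 applies. Initially $s_i=l_i$ and $s_j=r_j$ for $j\ne i$. By $(\dagger)$, the reachable states are exactly those with total deficit
$$\sum_j(r_j-s_j)=\ell_i.$$
The leader is on an arch or an ascent, and the others are on arches or descents. There are three possibilities.

*The leader is on an arch.* All $r_j$ are integers, so (Z3) never applies. Suppose an occupied arch had $\ell_j<\ell_i$. Assigning deficit $\ell_j$ to $j$ and the rest to $i$ would give a crash by (Z2). So all occupied arches have $\ell_j\ge\ell_i$, and the exits correspond exactly to those with $\ell_j=\ell_i$. Layer 2 has the same effect.

*The leader is on an ascent, and some $j$ is on an arch.* Here $\ell_j\ne\ell_i$. If $\ell_j<\ell_i$, the preceding assignment gives a crash. If $\ell_j>\ell_i$, assigning the whole deficit to $j$ gives a crash by (Z3). So this case does not occur.

*The leader is on an ascent, and all the others are on descents.* Put $d=\sum_{j\ne i}\ell_j$. Rule (Z2) applies only to the initial state. A state with $s_i=r_i$ exists exactly when $d\ge\ell_i$. It gives a crash if $d>\ell_i$, and the unique top exit if $d=\ell_i$. Layer 3, where the weights sum to $d-\ell_i$, has the same effect.

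All these exit states have toll vector zero, so the party passes the tolls of layer 1 or layer 5 on its way out. This proves the claim.

The pieces have bounded width. Hence $P$ contains positions outside the strip, and by the claim these are exactly the outside positions of a safe class $P'$ of the new system. Every position of $P$ or $P'$ is within bounded distance of one of them. So $P'$ is again a counterexample.

No piece has gained extrema. The zigzag containing the chosen slope had at least two extrema and now has at most one. This contradicts minimality. ∎

## 6. Proof of Proposition 7

Let $K=D_1\times_kD_2$. Its maximal ideal is $\mathfrak m=(x)\oplus(y)$, where $x,y$ come from uniformizers of $D_1,D_2$. We use the decomposition into string and band modules, due to Nazarova–Roiter [NR] and Levy [Le]. For $k[[x,y]]/(xy)$ it is due to Gelfand–Ponomarev [GP].

> **Classification.** Every $K$-module $M$ of finite length has a presentation of the following form. There is a finite disjoint union of directed paths and directed cycles. Each vertex $v$ carries integers $a(v),b(v)\ge1$ and a free module $F_v$ of finite rank. Each arrow $v\to v^+$ carries an isomorphism $\theta:F_v\to F_{v^+}$. The module $M$ is the quotient of $F=\bigoplus_vF_v$ by the relations
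> $$x^{a(v)}f=y^{b(v^+)}\theta f\qquad(f\in F_v),$$
> together with $y^{b(v)}F_v=0$ at the first vertex and $x^{a(v)}F_v=0$ at the last vertex of each path. On a path, each $F_v$ has rank one. On a cycle of length $m$, the operator $T=\theta^m$ makes $V_v=F_v/\mathfrak mF_v$ a cyclic $k[T]$-module.

Fix $n\ge2$.

### Step 1. Reduction to a vector space

Put $\bar M=\bigoplus_vF_v/(x^{a(v)},y^{b(v)})F_v$ and
$$C=\ker(M^{\otimes n}\to\bar M^{\otimes n}).$$
The module $\bar M$ is straight by Lemma 5, and its diagonal classes lift to $M$. So it suffices to show that $H_1(S_n,C)$ is spanned by classes that map to diagonal classes.

For $\mathbf v=(v_1,\dots,v_n)$, put $F_{\mathbf v}=\bigotimes F_{v_i}$, $V_{\mathbf v}=\bigotimes V_{v_i}$, $a(\mathbf v)=\min a(v_i)$ and $b(\mathbf v)=\min b(v_i)$. The kernel of $F^{\otimes n}\to\bar M^{\otimes n}$ is
$$\bar N=\bigoplus_{\mathbf v}(x^{a(\mathbf v)},y^{b(\mathbf v)})F_{\mathbf v}.$$
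Multiplying the relations of $M$ by $x$ and $y$ shows that $\mathfrak m\bar N\subseteq N_n$. Hence $C$ is the quotient of the $k$-vector space
$$\bar N/\mathfrak m\bar N=\bigoplus_{\mathbf v}\big(x^{a(\mathbf v)}V_{\mathbf v}\oplus y^{b(\mathbf v)}V_{\mathbf v}\big)$$
by the relations of $M$, applied in each tensor slot. In such a relation, a term is zero if its exponent exceeds the relevant minimum.

For uniform notation, close each path into a cycle by adding a dummy vertex with very large $a$ and $b$, and take $T=1$ on this cycle. Since $n\ge2$, a relation moving one slot onto or off a dummy vertex, with no dummies in the other slots, reduces to the corresponding end relation of the path. Thus dummy-free tuples keep exactly their original relations and are not linked to any other tuples. We retain only the dummy-free tuples.

### Step 2. Unwinding the cycles

Call the cycles *colours*. For a colour $c$ of length $m_c$, number its vertices by $\mathbb Z/m_c$, and let $V_c$ be the space at vertex $0$. For $u\in V_c$ and $z\in\mathbb Z$, put $u[z]=\theta^zu$. Then
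$$u[z+m_c]=(Tu)[z].\tag{5}$$

Fix colours $\mathbf c=(c_1,\dots,c_n)$ for the slots. Put $V=\bigotimes_iV_{c_i}$ and $\Lambda=\prod_im_{c_i}\mathbb Z$. The $i$-th generator of $\Lambda$ acts on $V$ by $T$ in slot $i$.

For $\mathbf z\in\mathbb Z^n$, introduce two *sites* $X_{\mathbf z}$ and $Y_{\mathbf z}$. They stand for the maps $V\to C$ sending $u_1\otimes\dots\otimes u_n$ to
$$x^{a(\mathbf z)}\bigotimes_iu_i[z_i]\qquad\text{and}\qquad y^{b(\mathbf z)}\bigotimes_iu_i[z_i].\tag{6}$$
The relations of $C$ are indexed by pairs $(\mathbf z,i)$ and read
$$\varepsilon X_{\mathbf z}=\varepsilon'Y_{\mathbf z+e_i}.\tag{7}$$
Here $\varepsilon=1$ if slot $i$ attains the minimum $a(\mathbf z)$, and $\varepsilon=0$ otherwise. Similarly, $\varepsilon'$ records whether slot $i$ attains $b(\mathbf z+e_i)$.

Join the two sites in (7) by an edge if $\varepsilon=\varepsilon'=1$. Call a connected component *live* if no relation (7) sets one of its sites equal to zero. If $\mathcal P_{\mathbf c}$ is the set of live components, then
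$$C=\bigoplus_{\mathbf c}k[\mathcal P_{\mathbf c}]\otimes_{k\Lambda}V.\tag{8}$$

Associate with each colour a periodic track. Its $z$-th descending slope lies near the horizontal coordinate $z$ and runs from height $b(z)$ down to $-a(z)$. It is followed by an ascending slope up to $b(z+1)$. There are no tolls.

A pair $(\mathbf z,i)$ corresponds to the position at height $0$ with leader $i$ on the ascending slope following slope $z_i$, and every other climber $j$ on the descending slope $z_j$. Going down, the party crashes if $\varepsilon=0$, and reaches the junction $X_{\mathbf z}$ otherwise. Going up, it crashes if $\varepsilon'=0$, and reaches $Y_{\mathbf z+e_i}$ otherwise. So live components give safe classes, and Lemma 8 yields:

$(\ddagger)$ If distinct slots $i,j$ have the same colour and $z_i-z_j$ is bounded on a live component, then so is $z_i$.

### Step 3. The stabilizer of a live component

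Let $I_c$ be the set of slots of colour $c$. Fix a live component $P$, and let $G$ be its stabilizer in $\Lambda\rtimes\prod_cS_{I_c}$.

Let $W_c$ be the affine Weyl group generated by the reflections in the hyperplanes
$$z_i-z_j=rm_c\qquad(i\ne j\in I_c,\ r\in\mathbb Z).$$
It consists of the elements of $(m_c\mathbb Z)^{I_c}\rtimes S_{I_c}$ that preserve the coordinate sum. Put $W=\prod_cW_c$. We use standard facts about alcoves and parabolic subgroups [Hum].

Choose a closed alcove $\mathcal A$ containing a site of $P$. Let $G_0$ be generated by the reflections in those walls of $\mathcal A$ that contain a site of $P\cap\mathcal A$. A reflection fixing a site of $P$ preserves $P$, so $G_0\subseteq G$. Every reflection in $G_0$ is $G_0$-conjugate to a generator. Therefore **every reflection in $G_0$ fixes a site of $P$**.

Every closed alcove meeting $P$ is a $G_0$-translate of $\mathcal A$. To see this, note that an edge changes one coordinate by $1$, so both its ends lie in a common closed alcove. Moreover, the alcoves containing a point of $\mathcal A$ form one orbit of its stabilizer in $W$, and this stabilizer is generated by the reflections in the walls of $\mathcal A$ through that point. The assertion follows by induction along paths in $P$.

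The group $G_0$ is a product of standard parabolic subgroups $G_c\subseteq W_c$. Call $c$ *free* if $G_c=W_c$, and *confined* otherwise.

Let $c$ be confined. Then $|I_c|\ge2$ and $G_c$ is finite. So differences of coordinates of colour $c$ are bounded on $P$. By $(\ddagger)$, these coordinates are themselves bounded. Hence the $c$-component of any $g\in G$ preserves the coordinate sum and lies in $W_c$. Since $g\mathcal A$ is a $G_0$-translate of $\mathcal A$, and $W_c$ acts simply transitively on its alcoves, that component lies in $G_c$.

For a confined colour, $G_c$ fixes a vertex of its alcove, and hence a point of $(m_c\mathbb Z)^{I_c}$. After translating $P$ by an element of $\Lambda$, we may assume this point is $0$. Then $G_c$ is a subgroup of $S_{I_c}$ generated by transpositions.

We have proved the following.

- The image of $G$ in $S_n$ is
$$H=\prod_{c\text{ confined}}G_c\times\prod_{c\text{ free}}S_{I_c},$$
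and $H$ itself is contained in $G_0$.
- The lattice $\Lambda_P=G\cap\Lambda$ has zero coordinates in all confined slots. It contains $m_c(e_i-e_j)$ whenever $c$ is free and $i,j\in I_c$.

### Step 4. Homology

By (8), $C$ is a direct sum of $S_n$-modules $\operatorname{Ind}_H^{S_n}C_P$, where $C_P$ is the space of $\Lambda_P$-coinvariants of $V$. By Step 3,
$$C_P=\Big(\bigotimes_{c_i\text{ confined}}V_{c_i}\Big)\otimes V',$$
where $V'$ is a quotient of the tensor product of the remaining factors.

On $V'$, the operators $T$ in slots of the same colour coincide. Since each $V_c$ is a cyclic $k[T]$-module, $H$ acts trivially on $V'$. On the first factor, $H$ acts by permuting slots.

Choose bases of the confined spaces $V_c$. The stabilizer in $H$ of a tensor of basis vectors is generated by transpositions. For each free colour, span $V_c$ by the images of one cyclic generator under the powers of $T$. By Shapiro's lemma, $H_1(H,C_P)$ is spanned by classes
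$$[(ij),\ u_1\otimes\dots\otimes u_n],\qquad (ij)\in H,\quad u_j=T^ru_i,$$
where $r\in\mathbb Z$, and $r=0$ if the common colour $c$ of $i$ and $j$ is confined.

In both cases the reflection in $z_i-z_j=rm_c$ belongs to $G_0$, so it fixes a site of $P$. At that site, (5) gives
$$u_i[z_i]=(T^ru_i)[z_j]=u_j[z_j].$$
Evaluating by (6) at this site writes our element of $C$ as a scalar multiple of a pure tensor with equal $i$-th and $j$-th factors. So its class is diagonal.

Hence $B_n(M)=0$. This proves Proposition 7 and completes the proof of Theorem 1. ∎

## References

- [BCC] L. A. Bokut, Yuqun Chen, Yongshan Chen, *Gröbner–Shirshov bases for Lie algebras over a commutative algebra*, arXiv, June 2010.
- [Ca] P. Cartier, *Remarques sur le théorème de Birkhoff–Witt*, Ann. Scuola Norm. Sup. Pisa (3) 12 (1958).
- [Co] P. M. Cohn, *A remark on the Birkhoff–Witt theorem*, J. London Math. Soc. 38 (1963).
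- [GP] I. M. Gelfand, V. A. Ponomarev, *Indecomposable representations of the Lorentz group*, Russian Math. Surveys 23 (1968).
- [Hi] P. J. Higgins, *Baer invariants and the Birkhoff–Witt theorem*, J. Algebra 11 (1969).
- [Hu] T. W. Hungerford, *On the structure of principal ideal rings*, Pacific J. Math. 25 (1968).
- [Hum] J. E. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge University Press, 1990, Chapters 4–5.
- [KL] L. Klingler, L. S. Levy, *Representation type of commutative Noetherian rings I, II*, Pacific J. Math. 200 (2001).
- [La] M. Lazard, *Sur les algèbres enveloppantes universelles de certaines algèbres de Lie*, Publ. Sci. Univ. Alger Sér. A 1 (1954).
- [Le] L. S. Levy, *Mixed modules over ZG, G cyclic of prime order, and over related Dedekind pullbacks*, J. Algebra 71 (1981).
- [NR] L. A. Nazarova, A. V. Roiter, *Finitely generated modules over a dyad of two local Dedekind rings, and finite groups with an abelian normal divisor of index p*, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).
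- [Sh] A. I. Shirshov, *On the representation of Lie rings in associative rings*, Uspekhi Mat. Nauk 8 (1953).
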